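\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wt}{\widetilde}
\newcommand{\nh}[1]{\|#1\|_{H^1}}
\newcommand{\nn}[1]{\|#1\|_{L^2L^2}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\title{Classification of multi-solitons for the nonlinear Schr\"odinger equation}
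\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the solutions of the focusing nonlinear Schr\"odinger equation which converge in $H^1$, as $t\to+\infty$, to a given sum of $N$ ground state solitons with distinct velocities. No rate of convergence and no spectral hypothesis is assumed. In the $L^2$ supercritical case, these solutions form an $N$-parameter family. In dimension one, this is the family constructed by Combet, who left the classification open. In the subcritical and critical cases, there is exactly one such solution. The result holds for $p\geq 5/2$ in dimension one, and for all energy subcritical $p>2$ in higher dimension.
\end{abstract}

\section{Introduction}

\subsection{The nonlinear Schr\"odinger equation}

This paper concerns the equation
\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+\Delta u+f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad (t,x)\in\R\times\R^d,
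\end{equation}
where $p>1$, and $p<\frac{d+2}{d-2}$ if $d\geq3$. The Cauchy problem is locally well-posed in $H^1$ \cite{GV,Kato87}, and the flow preserves the mass and the energy
\[ M(u)=\int|u|^2,\qquad E(u)=\int|\nabla u|^2-\frac2{p+1}\int|u|^{p+1}. \]
The equation is called subcritical, critical or supercritical according as $p<1+\frac4d$, $p=1+\frac4d$ or $p>1+\frac4d$. For $c>0$, let $Q_c\in H^1$ be the positive radial solution of $\Delta Q_c+Q_c^p=cQ_c$. Each choice of $c_j>0$, $\gamma_j\in\R$ and $v_j,x_j\in\R^d$ gives a \emph{soliton}
\[ R_j(t,x)=Q_{c_j}(x-v_jt-x_j)e^{i\Theta_j(t,x)},\qquad \Theta_j=\tfrac12v_j\cdot x-\tfrac14|v_j|^2t+c_jt+\gamma_j. \]

\subsection{Multi-solitons}

Fix $N\geq2$ solitons with pairwise distinct velocities $v_1,\dots,v_N$, and let $R=\sum_jR_j$. An \emph{$N$-soliton} is a solution $u\in C([T_0,+\infty),H^1)$ of \eqref{NLS}, for some $T_0$, such that
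\begin{equation}\label{defmulti}
\nh{u(t)-R(t)}\longrightarrow0\quad\text{as }t\to+\infty.
\end{equation}
Two solutions which agree for large $t$ are identified. Existence is due to Merle in the critical case, to Martel and Merle in the subcritical case, and to C\^ote, Martel and Merle in the supercritical case.

\begin{theo}[\cite{Merle,MM,CMM}]\label{th:exist}
There exists at least one $N$-soliton.
\end{theo}

The following is known about the set of all $N$-solitons.
\begin{itemize}
\item For $d=1$ and $p>5$, Combet \cite{Combet} constructed an $N$-parameter family of $N$-solitons, extending the special solutions of Duyckaerts and Roudenko \cite{DR}. He expected it to contain every $N$-soliton.
\item For $d\leq2$ and $3\leq p\leq1+\frac4d$, C\^ote and Friederich \cite{CF} proved uniqueness among solutions for which \eqref{defmulti} holds at the rate $t^{-K}$, with $K$ large. In the critical case with $d\leq 2$, Cao, Su and Zhang \cite{CSZ} reached any $K>2$ (and any $K>\frac12$ in a weighted space), when the $c_j$ are close to each other or the $v_j$ are far apart. For large relative velocities and exponential rates, see \cite{LLT}.
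\item Classifications without a rate were obtained for the generalized Korteweg-de Vries equation by Martel \cite{Martel} and Combet \cite{CombetKdV}, and for the cubic Klein-Gordon equation in dimension three by Chen and Jendrej \cite{CJ}. For the energy critical wave equation, under a mild decay assumption, see \cite{MM26}.
\end{itemize}
The monotonicity formulas of \cite{Martel,CombetKdV} are not available for \eqref{NLS}. Dispersive methods give center-stable manifolds near sums of solitons \cite{ChenM}, but in weighted spaces.

\subsection{Main result and outline of the paper}

We assume from now on that
\begin{equation}\label{range}
p\geq\tfrac52\ \text{ if }d=1,\qquad p>2\ \text{ if }d=2,\qquad 2<p<\tfrac{d+2}{d-2}\ \text{ if }3\leq d\leq5.
\end{equation}

\begin{theo}\label{th:main}
Assume \eqref{range}, and let $R$ be a sum of $N\geq 2$ solitons with distinct velocities.
\begin{enumerate}[(i)]
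\item If $p>1+\frac4d$, there is a family $(\varphi_{A_1,\dots,A_N})_{(A_1,\dots,A_N)\in\R^N}$ of pairwise distinct $N$-solitons such that every $N$-soliton belongs to this family.
\item If $p\leq1+\frac4d$, there is exactly one $N$-soliton.
\end{enumerate}
In both cases, there is $\gamma>0$ such that every $N$-soliton satisfies $\nh{u(t)-R(t)}=O(e^{-\gamma t})$.
\end{theo}

\begin{rem}
For $d=1$ and $p>5$, the family is the one of \cite{Combet}, so (i) confirms the expectation stated there. Condition \eqref{range} contains all supercritical powers for $d\leq4$, all critical powers for $d\leq3$, and the cubic equation for $d\leq3$. We do not settle the cases $p\leq2$, nor $d=1$ with $2<p<\frac52$. The main obstruction is in estimates \eqref{far} and \eqref{near} below.
\end{rem}

As in \cite{Martel,CombetKdV,CJ}, the main point is that \eqref{defmulti} implies exponential convergence. Let $\eps$ be the difference between $u$ and a modulated sum of solitons. The proof has two parts.

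First, \eqref{defmulti} forces the phases and the positions of the solitons to converge. Using local virial identities and the conservation laws, we write a coercive quantity as a time derivative, up to small errors. This gives $\int^\infty\nh{\eps}^2dt<\infty$, and then $\nh{\eps(t)}=o(t^{-1/2})$.

Second, at this rate the nonlinear terms are too weak to create or absorb radiation on a time interval $[T,BT]$. The linearized flow around one soliton preserves a nonnegative form which equals the mass far from the soliton, except at small frequencies. It is the number of quasi-particles of Bogoliubov's theory. Since the mass is Galilean invariant, the $N$ forms can be glued together with a small error. The radiation therefore cannot disappear as $t\to+\infty$, so it is negligible. Internal modes, threshold resonances and embedded eigenvalues are all allowed.

Section \ref{sec:prelim} collects linear estimates. In Section \ref{sec:class}, we deduce Theorem \ref{th:main} from two propositions, following the successive perturbations of \cite{Combet}. Exponential convergence is proved in Section \ref{sec:exp} for $p\neq1+\frac4d$, and in Section \ref{sec:crit} for $p=1+\frac4d$. The localized energy used there comes from \cite{MMT,MM}, and localized virial functionals were used for uniqueness in \cite{CSZ}. Two proofs are postponed to the appendices.

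\section{Preliminary results}\label{sec:prelim}

\begin{notation}
\begin{enumerate}[(a)]
\item We set $(v,w)=\re\int v\bar w$ and $\vartheta=\min(1,p-2)$. The differential of $f$ on $\R^2$ is denoted by $f'$. The notation $O(t^{-\infty})$ means $O(t^{-k})$ for all $k$.
\item We write $L^qL^r$ for $L^q_tL^r_x$. A pair $(q,r)$ is admissible if $q,r\geq 2$, $\frac2q+\frac dr=\frac d2$ and $(q,r,d)\neq(2,\infty,2)$. The space $S^0$ is the intersection of $L^\infty L^2$ and of the finitely many admissible spaces used below, and $\|w\|_{S^1}=\|w\|_{S^0}+\|\nabla w\|_{S^0}$. We use the Strichartz estimates \cite{KT} freely.
\item We fix an admissible pair $(q,r)$ with
\begin{equation}\label{qr}
q>2,\qquad r\geq p+1,\qquad 2/q'\leq p-1.
\end{equation}
By \eqref{range}, one can take $(4,\infty)$ if $d=1$, and $q$ close to $2$ if $d\geq2$.
\end{enumerate}
\end{notation}

\subsection{Linearized operator around a stationary soliton}

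Let $Q=Q_c$, $L=L_c=-\Delta+c-f'(Q)$ and $\Lambda=\frac2{p-1}+x\cdot\nabla$. The linearized equation is $i\partial_tw=Lw$. One has $(\Lambda Q,Q)=(\frac2{p-1}-\frac d2)M(Q)$ and
\begin{equation}\label{alg}
L(iQ)=L\partial_kQ=0,\quad L\Lambda Q=-2cQ,\quad L(ix_kQ)=-2i\partial_kQ,\quad LQ=(1-p)Q^p.
\end{equation}
Let $\Z^0_c$ be the real span of $iQ$, $\partial_kQ$, $\Lambda Q$, $ix_kQ$ for $1\leq k\leq d$. In the critical case, we add $i|x|^2Q$ and the real radial function $\varrho$, where
\begin{equation}\label{algc}
L(i|x|^2Q)=-4i\Lambda Q,\qquad L\varrho=|x|^2Q,\qquad (Q,\varrho)\neq0.
\end{equation}
Thus $iL$ is nilpotent on $\Z_c^0$.

\begin{prop}[\cite{Weinstein,Grillakis,DR,CMM}]\label{coer}
In the supercritical case, there are $e_c>0$ and $Y_c^\pm$ such that $iLY_c^\pm=\pm e_cY_c^\pm$ and $(Y_c^+,iY_c^-)=1$. Let $\Z_c=\Z_c^0\oplus\R Y_c^+\oplus\R Y_c^-$ in this case, and $\Z_c=\Z_c^0$ otherwise. The elements of $\Z_c$ and their derivatives decay exponentially, the form $(\cdot,i\,\cdot)$ is nondegenerate on $\Z_c$, and
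\begin{equation}\label{coereq}
\nh{w}^2\leq C(Lw,w)+C'\sum_Z(w,iZ)^2,
\end{equation}
where $Z$ runs over the above basis of $\Z_c$. In the critical case, $Z=\Lambda Q$ may be omitted.
\end{prop}

In \cite{DR,CMM}, coercivity is stated for $w$ orthogonal to $iQ$, $\nabla Q$ and $iY_c^\pm$. One obtains \eqref{coereq} by subtracting from $w$ an element of $\ker L$. By scaling, $e_c=ce_1$. (The exponent $3/2$ printed in \cite{Combet} should read $1$.)

We fix $\rho(x)=e^{-a\langle x\rangle}$, with $a>0$ so small that $Q_c^\vartheta$, the elements of $\Z_c$ and their gradients are $O(\rho^3)$ for $c$ near $c_1,\dots,c_N$. On a time interval, we set
\[ \|F\|_*=\inf\big\{\|F_1\|_{L^1L^2}+\|F_2\|_{L^{q'}L^{r'}}+\nn{\rho^{-1}F_3}\ ;\ F=F_1+F_2+F_3\big\}. \]
The next lemma is proved in Appendix \ref{appA}.

\begin{lem}\label{number}
Let $0<\eta<1$, and let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\eta^2]$ and to $1$ on $[4\eta^2,+\infty)$. There is a symmetric real bilinear form $n$ on $L^2$ such that $0\leq n(w,w)\leq C\|w\|_{L^2}^2$, with $C$ independent of $\eta$, and such that the following holds.
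\begin{enumerate}[(i)]
\item If $i\partial_tw=Lw+g+F$ on $[t_1,t_2]$, then
\[ \Big|\big[n(w,w)\big]_{t_1}^{t_2}-2\int_{t_1}^{t_2}n(w,-ig)\,dt\Big|\leq C_\eta\|F\|_*\big(\|w\|_{L^\infty L^2}+\|g\|_{L^1L^2}+\|F\|_*\big). \]
\item As $\sigma\to+\infty$, $n(w,g)-(\psi(-\Delta)w,g)\to0$ uniformly for $\nh w\leq1$, $\|g\|_{L^2}\leq1$ and $g$ supported in $\{|x|\geq\sigma\}$.
\end{enumerate}
\end{lem}

\subsection{Estimates for the free equation}

On time intervals of length at most $1$, the H\"older and Sobolev inequalities give
\begin{gather}
\|f(w)\|_{L^{q'}W^{1,r'}}\lesssim\|w\|_{S^1}^p,\qquad \|w\|_{L^4L^4}+\|w\|_{L^{2p-2}L^{2p-2}}\lesssim\|w\|_{S^1},\label{prod1}\\
\big\||w_1|^{m-1}w_2w_3\big\|_{L^1L^2}\lesssim\|w_1\|_{S^1}^{m-1}\|w_2\|_{S^1}\|w_3\|_{S^0},\qquad m\in\{1,p-1\}.\label{prod2}
\end{gather}
For the first bound, put each factor in $L^{pr'}_x$ and note that $2<pr'\leq p+1$. For the last one, use $S^1\subset L^mL^\infty$ if $d\leq3$, and use $S^1\subset L^{2m}L^{dm}$, $S^0\subset L^2L^{2d/(d-2)}$ if $d=4,5$.

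Let $\|z\|_\X=\sup_{\sigma\geq1}\sigma^{-1/2}\|z\|_{L^2(\R\times\{|x|<\sigma\})}$ and $\mathcal IF=\int_{-\infty}^te^{i(t-s)\Delta}F(s)\,ds$. The local smoothing estimates (see \cite{KPV}) read
\begin{equation}\label{smooth}
\||\nabla|^{1/2}e^{it\Delta}w\|_\X\lesssim\|w\|_{L^2},\qquad \|\nabla\mathcal IF\|_\X\lesssim\nn{\langle x\rangle F}.
\end{equation}
The second one follows by a Fourier transform in all variables but $x_k$, since the kernel of $\partial_k(-\partial_k^2-\lambda)^{-1}$ on $\R$ is bounded by $\frac12$ for $\lambda\notin\R$.

For $\nu\geq1$, let $\Pi_\nu$ be a smooth Fourier cutoff in $x$, with symbol $0$ for $|\xi|\leq\nu$ and $1$ for $|\xi|\geq2\nu$. For $k=0,1$, one has
\begin{equation}\label{smooth2}
\|\nabla^k\Pi_\nu\mathcal I(F_1+F_2+F_3)\|_\X\lesssim\nu^{-\frac12}\big(\|F_1\|_{L^1H^k}+\|F_2\|_{L^{q'}W^{k,r'}}\big)+\nu^{k-1}\nn{\langle x\rangle F_3}.
\end{equation}
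For $F_1$ and $F_2$, this follows from \eqref{smooth}, the dual Strichartz estimates and the Christ-Kiselev lemma \cite{CK}, which applies because $q'<2$. For $F_3$, use that $\Pi_\nu\Delta^{-1}\nabla$ has norm $O(\nu^{-1})$ on $\langle x\rangle^{-1}L^2$.

\subsection{Notation for multi-solitons}

We write $Q_j,L_j,\Z_j,e_j$ for $Q_{c_j},L_{c_j},\Z_{c_j},e_{c_j}$, and
\[ \G_j(t)w=e^{i\Theta_j(t,x)}w(x-v_jt-x_j),\qquad Y_j^\pm(t)=\G_j(t)Y_{c_j}^\pm. \]
Fix $r_0>0$ such that the balls $B(v_j,4r_0)$ are disjoint and contained in $B(0,1/r_0)$. Let
\[ \Omega=\{y\ ;\ |y|<1/r_0,\ \min_j|y-v_j|>r_0\},\qquad \Omega'=\{y\ ;\ \min_j|y-v_j|>r_0/2\}. \]
Let $\phi_j=\phi_j^0(x/t)$, where the $\phi_j^0$ are squares of smooth functions, $\sum_j\phi_j^0=1$, $\phi_j^0=1$ on $B(v_j,r_0)$, and $\nabla\phi_j^0$ is supported in $\overline\Omega$.

Finally, we fix $\gamma>0$ so small that the interactions between different solitons, and the tails of the solitons on $t\Omega'$, are $O(e^{-2\gamma t})$ in all the norms below. In the supercritical case, we also require $4\gamma<\min_je_j$. All times are taken large.

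\section{Classification of the multi-solitons}\label{sec:class}

Theorem \ref{th:main} is a consequence of two propositions. The first one is the heart of the paper.

\begin{prop}\label{expo}
Every $N$-soliton satisfies $\nh{u(t)-R(t)}=O(e^{-\gamma t})$.
\end{prop}

The second one is proved in Appendix \ref{appB}. For $d=1$, its part (i) is \cite[Proposition 3.1]{Combet}. Remainders are measured in $H^1$.

\begin{prop}\label{diff}
There is $\kappa>0$ such that the following holds for every $N$-soliton $\varphi$.
\begin{enumerate}[(i)]
\item If $p>1+\frac4d$, $1\leq j\leq N$ and $A_j\in\R$, there is an $N$-soliton $u$ such that
\[ u(t)=\varphi(t)+A_je^{-e_jt}Y_j^+(t)+O(e^{-(e_j+\kappa)t}). \]
\item If $u\neq\varphi$ is an $N$-soliton, then $p>1+\frac4d$, and there are $\lambda\in\{e_1,\dots,e_N\}$ and real numbers $A_j$, not all zero, such that
\[ u(t)=\varphi(t)+e^{-\lambda t}\sum_{j\,:\,e_j=\lambda}A_jY_j^+(t)+o(e^{-\lambda t}). \]
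\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\varphi$ be given by Theorem \ref{th:exist}. If $p\leq1+\frac4d$, it is unique by Proposition \ref{diff} (ii).

Let $p>1+\frac4d$, and relabel the solitons so that $e_1\leq\dots\leq e_N$. Starting from $\varphi$, Proposition \ref{diff} (i) gives successively $N$-solitons such that
\begin{equation}\label{family}
\varphi_{A_1,\dots,A_j}=\varphi_{A_1,\dots,A_{j-1}}+A_je^{-e_jt}Y_j^++O(e^{-(e_j+\kappa)t}).
\end{equation}
The $Y_j^+(t)$ are asymptotically orthogonal. If $A$ and $A'$ in $\R^N$ first differ at the index $j$, then $\nh{\varphi_A-\varphi_{A'}}\gtrsim e^{-e_jt}$ by \eqref{family}. Hence the members of the family are distinct.

Now let $u$ be any $N$-soliton. Suppose that $k=0$, or that $e_k<e_{k+1}$ and $u-\varphi_{A_1,\dots,A_k}=o(e^{-e_kt})$. Let $l$ be the largest index with $e_l=e_{k+1}$. By Proposition \ref{diff} (ii), there are $A_{k+1},\dots,A_l$, possibly all zero, such that
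\[ u-\varphi_{A_1,\dots,A_k}=\sum_{j=k+1}^lA_je^{-e_jt}Y_j^++o(e^{-e_lt}). \]
By \eqref{family}, $u-\varphi_{A_1,\dots,A_l}=o(e^{-e_lt})$. After finitely many steps, $u-\varphi_{A_1,\dots,A_N}=o(e^{-e_Nt})$, and Proposition \ref{diff} (ii) gives $u=\varphi_{A_1,\dots,A_N}$.
\end{proof}

\section{Exponential convergence}\label{sec:exp}

In this section, we prove Proposition \ref{expo} for $p\neq1+\frac4d$. We fix an $N$-soliton $u$. We shall use the local conservation laws
\begin{equation}\label{local}
\begin{gathered}
\partial_t|u|^2=-2\nabla\cdot\im(\bar u\nabla u),\\
\partial_t\im(\bar u\partial_ku)=-2\nabla\cdot\re(\partial_k\bar u\nabla u)+\partial_k\Big(\tfrac12\Delta|u|^2+\tfrac{p-1}{p+1}|u|^{p+1}\Big),
\end{gathered}
\end{equation}
which also hold for $u_j=\G_j^{-1}u$. By \eqref{defmulti}, $M(u)=\sum_jM(Q_j)$ and $E(u)=\sum_j(E(Q_j)+\frac14|v_j|^2M(Q_j))$.

\subsection{Equation of $\eps$}

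Since $(\Lambda Q_j,Q_j)\neq0$, the implicit function theorem gives $C^1$ functions $\theta_j(t)\in\R$ and $y_j(t)\in\R^d$, \emph{tending to zero}, such that, with
\[ \T_jw=e^{i\theta_j}\G_j[w(\cdot-y_j)],\qquad \wt R_j=\T_jQ_j,\qquad \eps=u-\sum_j\wt R_j,\qquad \eps_j=\T_j^{-1}\eps, \]
one has $(\eps_j,i\Lambda Q_j)=0$ and $(\eps_j,xQ_j)=0$. We set $\delta(t)=\nh{\eps(t)}+e^{-\gamma t}$, which tends to zero. With $D_j=\dot\theta_j+i\dot y_j\cdot\nabla$, we find
\begin{gather}
i\partial_t\eps+\Delta\eps+f(u)-\sum_jf(\wt R_j)=\sum_j\T_jD_jQ_j,\label{eqeps}\\
i\partial_t\eps_j=L_j\eps_j+D_j(Q_j+\eps_j)-\mathcal N_j+\mathcal R_j.\label{eqepsj}
\end{gather}
Here $\mathcal N_j=f(Q_j+\eps_j)-f(Q_j)-f'(Q_j)\eps_j$, and $\mathcal R_j$ collects the terms which involve the other solitons:
\[ |\mathcal R_j|\lesssim\sum_{k\neq j}\big(1+|\eps_j|^{p-1}+|\dot\theta_k|+|\dot y_k|\big)\rho^2\big(x-(v_k-v_j)t\big). \]
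For $Z\in\Z_j$ or $Z=Q_j$, it follows that
\begin{equation}\label{test}
\frac d{dt}(\eps_j,iZ)=-(\eps_j,L_jZ)-(D_j(Q_j+\eps_j),Z)+(\mathcal N_j-\mathcal R_j,Z).
\end{equation}
Let $m_j=(\eps_j,Q_j)$, $\pi_j=(\eps_j,i\nabla Q_j)$ and $\alpha_j^\pm=(\eps_j,iY_{c_j}^\pm)$. The $\alpha_j^\pm$ are absent in the subcritical case. Taking $Z=\Lambda Q_j$ and $Z=ixQ_j$ in \eqref{test}, and using \eqref{alg}, we get $|\dot\theta_j|+|\dot y_j|\lesssim\delta$ and
\begin{equation}\label{mod1}
\dot\theta_j=\frac{2c_j}{(\Lambda Q_j,Q_j)}m_j+O(\delta^2),\qquad \dot y_j=-\frac4{M(Q_j)}\pi_j+O(\delta^2).
\end{equation}
For $Z=iQ_j$, $\nabla Q_j$ and $Y_{c_j}^\pm$, the term $(D_jQ_j,Z)$ vanishes. Hence
\begin{equation}\label{mod2}
|\dot m_j|+|\dot\pi_j|+|\dot\alpha_j^\pm\mp e_j\alpha_j^\pm|\lesssim\delta^2.
\end{equation}
Finally, \eqref{eqeps}, \eqref{prod2} and the Strichartz estimates give
\begin{equation}\label{locstr}
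\|\eps\|_{S^1([t,t+1])}\lesssim\sup_{[t,t+1]}\delta.
\end{equation}

\subsection{Square integrability}\label{sec:L2}

\begin{lem}\label{L2}
One has $\int^{+\infty}\delta^2\,dt<+\infty$.
\end{lem}

\begin{proof}
\emph{Step 1: localized identities.} Let $\chi(t,x)=\chi_0(\log|x|/\log t)^2$, where $\chi_0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,+\infty)$. The derivatives of $\chi$ are supported in $t^{1/4}\leq|x|\leq t^{1/2}$, where the solitons are $O(t^{-\infty})$. Moreover, $|x|^k|\nabla^k\chi|\lesssim1/\log t$ for $k\geq1$, and $|\partial_t\chi|\lesssim1/t$. Define
\begin{gather*}
M_j=\int\chi|u_j|^2-\int Q_j^2,\qquad K_j=\int\chi|\nabla u_j|^2-\int|\nabla Q_j|^2,\qquad U_j=\int\chi|u_j|^{p+1}-\int Q_j^{p+1},\\
P_j=\im\int\chi\bar u_j\nabla u_j,\qquad X_j=\int\chi x|u_j|^2,\qquad I_j=\im\int\chi\bar u_j\,x\cdot\nabla u_j,
\end{gather*}
and $E_j=K_j-\frac2{p+1}U_j$, $H_j=E_j+c_jM_j$. Let $\chi_j=\chi(t,x-v_jt-x_j)$ and $\chi_*=1-\sum_j\chi_j$. We denote by $\E$ any quantity which is $o(\delta^2)+O(t^{-\infty})$.

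By \eqref{local} and the Pohozaev identity $2\int|\nabla Q_j|^2=\frac{d(p-1)}{p+1}\int Q_j^{p+1}$,
\begin{equation}\label{virial}
\dot X_j=2P_j+\E,\qquad \dot I_j=2K_j-\tfrac{d(p-1)}{p+1}U_j+\E,\qquad |X_j|+|I_j|\lesssim1+t^{1/2}\delta^2.
\end{equation}
The conservation of mass and energy reads
\begin{equation}\label{cons}
\sum_jM_j+\int\chi_*|\eps|^2=\E,\qquad \sum_j\Big(E_j+v_j\cdot P_j+\tfrac14|v_j|^2M_j\Big)+\int\chi_*|\nabla\eps|^2=\E.
\end{equation}
By the equation of $Q_j$, we have $H_j=(L_jw,w)+\E$ with $w=\T_j^{-1}(\chi_j^{1/2}\eps)$. Thus \eqref{coereq} and the orthogonality conditions give
\begin{equation}\label{Hj}
\int\chi_j(|\nabla\eps|^2+|\eps|^2)\leq CH_j+C'\big(m_j^2+|\pi_j|^2+|\alpha_j^+|^2+|\alpha_j^-|^2\big)+\E.
\end{equation}

\emph{Step 2: averages in time.} Suppose that $\D(\tau)=\int_{t_0}^\tau\delta^2$ tends to infinity. There is a sequence $\tau_n\to+\infty$ with $\tau_n^{1/2}\delta(\tau_n)^2=o(\D(\tau_n))$. Otherwise $\D'\gtrsim\tau^{-1/2}\D$ for large $\tau$, which is incompatible with $\D(\tau)=O(\tau)$. We write $g\equiv0$ if
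\[ \int_{t_0}^{\tau_n}g\,dt=o(\D(\tau_n)). \]
Then $\E\equiv0$, and $\dot g\equiv0$ whenever $|g|\lesssim1+t^{1/2}\delta^2$. We shall prove that $\delta^2\equiv0$, which is absurd.

Since $\theta_j\to0$ and $\dot m_j=O(\delta^2)$, we have $\dot\theta_jm_j=(\theta_jm_j)'-\theta_j\dot m_j\equiv0$. In the same way, $\dot y_j\cdot\pi_j\equiv0$. By \eqref{mod1}, it follows that $m_j^2\equiv0$ and $|\pi_j|^2\equiv0$. Computing the derivative of $|\alpha_j^\pm|^2$ from \eqref{mod2}, we also get $|\alpha_j^\pm|^2\equiv0$.

Next, take $Z=Q_j$ in \eqref{test}:
\[ \frac d{dt}\Big[(\eps_j,iQ_j)+M(Q_j)\theta_j\Big]=(p-1)(\eps_j,Q_j^p)+(\mathcal N_j,Q_j)-\dot\theta_jm_j-\dot y_j\cdot\pi_j+\E. \]
Taylor's formula gives
\[ (\mathcal N_j,Q_j)=\tfrac{p-1}2(f'(Q_j)\eps_j,\eps_j)+\E,\qquad \tfrac1{p+1}U_j=(\eps_j,Q_j^p)+\tfrac12(f'(Q_j)\eps_j,\eps_j)+\E. \]
Therefore $U_j\equiv0$. By \eqref{virial}, $K_j\equiv0$ and $P_j\equiv0$. In particular,
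\begin{equation}\label{key}
E_j\equiv0,\qquad P_j\equiv0,\qquad H_j-c_jM_j\equiv0.
\end{equation}
Adding the two identities in \eqref{cons}, we obtain
\[ \sum_j\frac{1+|v_j|^2/4}{c_j}H_j+\int\chi_*(|\nabla\eps|^2+|\eps|^2)\equiv0. \]
By \eqref{Hj}, this implies $\delta^2\equiv0$.
\end{proof}

\subsection{Localized Weinstein functional}\label{sec:W}

We measure the part of $\eps$ which lies between the solitons by
\[ \Gamma(t)=\int_{t\Omega}(|\nabla\eps|^2+|\eps|^2),\qquad G_0(t)=\int_t^{+\infty}\Gamma(s)\frac{ds}s,\qquad G(t)=G_0(t)+e^{-2\gamma t}. \]
Lemma \ref{L2} shows that $tG(t)\to0$.

\begin{lem}\label{back}
For $t$ large, $\delta^2+|m_j|+|\pi_j|+|\dot\theta_j|+|\dot y_j|\lesssim G$.
\end{lem}

\begin{proof}
The quantities $\wt M_j=\int\phi_j|u|^2-M(Q_j)$ and $\wt P_j=\im\int\phi_j\bar u\nabla u-\frac12v_jM(Q_j)$ tend to zero. By \eqref{local} and the Sobolev inequality on $t\Omega$, their derivatives are $O((\Gamma+e^{-2\gamma t})/t)$. Hence $|\wt M_j|+|\wt P_j|\lesssim G$. Since
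\[ \wt M_j=2m_j+O(\delta^2),\qquad \wt P_j-\tfrac12v_j\wt M_j=-2\pi_j+O(\delta^2), \]
we get $|m_j|+|\pi_j|\lesssim G+\delta^2$. With $w_j=\T_j^{-1}(\phi_j^{1/2}\eps)$, the conservation of energy gives
\begin{equation}\label{weinstein}
\sum_j\Big[\big(c_j+\tfrac14|v_j|^2\big)\wt M_j-v_j\cdot\wt P_j\Big]=\sum_j(L_jw_j,w_j)+o(\delta^2)+O(e^{-2\gamma t}).
\end{equation}
By \eqref{coereq}, $\delta^2\lesssim G+\alpha_++\alpha_-$, where $\alpha_\pm=\sum_j|\alpha_j^\pm|^2$. In view of \eqref{mod1}, it remains to show that $\alpha_\pm\lesssim G$.

Let $e_*=\min_je_j>4\gamma$. By \eqref{mod2} and $\Gamma\leq\delta^2$,
\[ \pm\dot\alpha_\pm\geq2e_*\alpha_\pm-o(G+\alpha_++\alpha_-),\qquad 0\leq-\dot G\leq2\gamma G+o(G+\alpha_++\alpha_-). \]
The function $\alpha_+-\alpha_--G$ thus has a positive derivative at every large time where it is nonnegative. As it tends to zero, it must be negative for large $t$. Consequently, at a large time where $\alpha_-\geq G$, one has $\dot\alpha_-\leq-e_*\alpha_-$ and $\dot\alpha_--\dot G<0$. The inequality $\alpha_-\geq G$ cannot hold for all large $t$, because $G\geq e^{-2\gamma t}$. Once it fails, it fails at all later times. Hence $\alpha_-\leq G$ and $\alpha_+\leq2G$ for large $t$.
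\end{proof}

By Lemma \ref{back}, there is $K\geq1$ such that $-\dot G_0\leq KG/t$, that is, $(t^KG_0)'\geq-Kt^{K-1}e^{-2\gamma t}$. If $\liminf t^KG_0=0$, we integrate and find $G\lesssim e^{-2\gamma t}$. Then $\delta$, $\theta_j$ and $y_j$ are $O(e^{-\gamma t})$, and Proposition \ref{expo} is proved.

We now suppose that $\liminf t^KG_0>0$, and we look for a contradiction. In this case $G\leq2G_0$ for large $t$, so $G(t)\lesssim G(2t)$. Since $tG(t)\to0$, there is a sequence of times $T\to+\infty$ such that $tG(t)\leq TG(T)$ for all $t\geq T$. Setting $\beta=G(T)^{1/2}$, we have
\begin{equation}\label{peak}
G(t)\leq\frac Tt\beta^2\ \text{ for }t\geq T,\qquad T\beta^2\to0,\qquad \beta\geq T^{-K},\qquad G(2T)\gtrsim\beta^2.
\end{equation}
From now on, $o(\cdot)$ refers to the limit along this sequence, all other parameters being fixed.

Let $B>2$ be fixed and $J=[T,BT]$. By \eqref{qr}, \eqref{prod1}, \eqref{locstr} and \eqref{peak},
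\begin{equation}\label{far}
\|f(\eps)\|_{L^{q'}(J,W^{1,r'})}\lesssim T^{1/q'}\beta^p=o(\beta).
\end{equation}
For bounded $z_1$ and all $z_2\in\mathbb C$, one has
\[ |f(z_1+z_2)-f(z_1)-f'(z_1)z_2-f(z_2)|\lesssim|z_1|^\vartheta\big(|z_2|^2+|z_2|^{\max(2,p-1)}\big). \]
Using \eqref{prod1} again, we deduce that, on $J$,
\begin{equation}\label{near}
\nn{\rho^{-1}(\mathcal N_j-f(\eps_j))}+\nn{\rho^{-1}D_jQ_j}\lesssim T^{1/2}\beta^2=o(\beta).
\end{equation}
For the same reason, \eqref{eqeps} can be written on $J$ as
\begin{equation}\label{eqfree}
(i\partial_t+\Delta)\eps=-f(\eps)-\sum_jf'(\wt R_j)\eps+\sum_j\G_jS_j',\qquad \nn{\rho^{-1}S_j'}=o(\beta).
\end{equation}
We also fix $\chi_T(x)=\chi^1(x/T)$, where $0\leq\chi^1\leq1$ is smooth, equal to $1$ near $0$, and supported in $|x|\leq r_0/4$.

\subsection{Control of the mass away from the solitons}

\begin{lem}\label{mass}
For every $B>2$, one has $\int_{2T}^{BT}\int_{t\Omega'}|\eps|^2\,dx\,dt=o(T\beta^2)$.
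\end{lem}

\begin{proof}
Let $B'>B$ and $0<\eta<1$. Let $n_j$ be the form given by Lemma \ref{number} for $c=c_j$. By \eqref{eqepsj}, the function $w_j=\chi_T\eps_j$ satisfies $i\partial_tw_j=L_jw_j+g_j+F_j$, where
\[ g_j=2\nabla\chi_T\cdot\nabla\eps_j,\qquad F_j=(\Delta\chi_T)\eps_j+\chi_T\big(D_j(Q_j+\eps_j)-\mathcal N_j+\mathcal R_j\big). \]
On $[T,B'T]$, we have $\|g_j\|_{L^2}\lesssim\beta/T$. The terms $(\Delta\chi_T)\eps_j$, $\chi_TD_j\eps_j$ and $\chi_T\mathcal R_j$ are $o(\beta)$ in $L^1L^2$. Together with \eqref{far} and \eqref{near}, this gives $\|F_j\|_*=o(\beta)$.

Consider
\[ \mathcal Q(t)=M(u)-\sum_j\int\chi_T^2|\T_j^{-1}u|^2+\sum_jn_j(w_j,w_j). \]
The first two terms give the mass of $u$ outside the $N$ cutoffs. Since $n_j\geq0$,
\begin{equation}\label{Qbounds}
\int_{t\Omega'}|\eps|^2-o(\beta^2)\leq\mathcal Q(t)\leq C\frac Tt\beta^2+o(\beta^2),
\end{equation}
with $C$ independent of $\eta$ and $B'$. By \eqref{local},
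\[ \frac d{dt}\int\chi_T^2|\T_j^{-1}u|^2=2\int\nabla(\chi_T^2)\cdot\im(\bar\eps_j\nabla\eps_j)+o(\beta^2/T)=2(w_j,-ig_j)+o(\beta^2/T). \]
On the other hand, $g_j$ is supported in $|x|\gtrsim T$, so Lemma \ref{number} (ii) gives
\[ n_j(w_j,-ig_j)=(w_j,-ig_j)-\big((1-\psi(-\Delta))w_j,-ig_j\big)+o(\beta^2/T). \]
The function $(1-\psi(-\Delta))w_j$ has frequencies $|\xi|\leq2\eta$. Moving the derivative in $g_j$ onto it, we bound the second term on the right by $C(\eta+T^{-1})\beta^2/T$. Hence Lemma \ref{number} (i) yields, for $t\in[T,B'T]$,
\[ |\mathcal Q(t)-\mathcal Q(B'T)|\leq CB'\eta\beta^2+o(\beta^2). \]
By \eqref{Qbounds}, $\int_{t\Omega'}|\eps|^2\leq C(1/B'+B'\eta)\beta^2+o(\beta^2)$ uniformly on $[T,BT]$. We conclude by choosing $B'$ large and then $\eta$ small.
\end{proof}

\subsection{Control of the high frequencies}

\begin{lem}\label{high}
For every $B>2$ and all large $\nu$, one has
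\[ \int_{2T}^{BT}\int_{t\Omega}|\nabla\Pi_{4\nu}\eps|^2\,dx\,dt\leq\big(C_B\nu^{-1}+o(1)\big)T\beta^2. \]
\end{lem}

\begin{proof}
Let $\zeta(t)=\zeta_0(t/T)$, where $0\leq\zeta_0\in C_c^\infty((1,B+1))$ equals $1$ on $[2,B]$. Let $\wt\zeta$ be a cutoff of the same kind, equal to $1$ on the support of $\zeta$. Set $z=\zeta\eps$ and $z_j=\G_j^{-1}z$. By \eqref{eqfree},
\begin{equation}\label{eqz}
(i\partial_t+\Delta)z=i\zeta'\eps-\zeta f(\eps)+\sum_j\G_jS_j,\qquad S_j=-V_jz_j+\zeta S_j',\qquad V_j=\wt\zeta f'(\G_j^{-1}\wt R_j).
\end{equation}
Note that $\|\zeta'\eps\|_{L^1H^1}\lesssim\beta$ and $\nn{\rho^{-1}S_j}\lesssim T^{1/2}\beta$.

Let $h$ be a Fourier multiplier in time with smooth, real, even symbol $h_0(\tau/\nu^2)$, equal to $0$ for $|\tau|\leq8\nu^2$ and to $1$ for $|\tau|\geq9\nu^2$. Then $1-h$ is the convolution with a real Schwartz function $\mathsf k$, whose $L^1$ norm does not depend on $\nu$. Implicit constants below are independent of $\nu$.

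\emph{Step 1: the part $hS_j$ is small.} We have
\[ (i\partial_t+\Delta-c_j)(\chi_Tz_j)=\chi_TS_j+F_1+F_2,\qquad \|F_1\|_{L^1L^2}\lesssim\beta,\qquad\|F_2\|_{L^{q'}L^{r'}}=o(\beta). \]
Indeed, $F_2$ comes from $\zeta f(\eps)$, while $F_1$ contains $[\Delta,\chi_T]z_j$, the term $\zeta'\eps$ and the tails of the other $S_k$. Apply $h$ to this equation. We estimate $\Pi_\nu h\chi_Tz_j$ by \eqref{smooth2} with $k=0$.

On the Fourier support of $(1-\Pi_\nu)h\chi_Tz_j$, the symbol of $i\partial_t+\Delta-c_j$ has modulus at least $|\tau|/4$. Dividing by it, we bound this function in $L^2L^2$ by
\[ C\nu^{-2}\nn{hS_j}+C\nu^{-1}\|F_1\|_{L^1L^2}+C_\nu\|F_2\|_{L^{q'}L^{r'}}. \]
Here we used the Hausdorff-Young inequality in $t$ and, for $F_2$, Bernstein's inequality in $x$. Since $\rho(1-\chi_T)$ is exponentially small in $T$, we obtain
\begin{equation}\label{h1}
\nn{\rho hz_j}\lesssim\nu^{-1}\nn{\rho^{-1}hS_j}+\nu^{-1/2}\beta+o(\beta).
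\end{equation}
By Lemma \ref{back} and \eqref{peak}, $|\partial_tV_j|\lesssim\rho^2/T$. Thus $\nn{\rho^{-1}[h,V_j]z_j}\lesssim T^{-1/2}\beta$, and
\begin{equation}\label{h2}
\nn{\rho^{-1}hS_j}\lesssim\nn{\rho hz_j}+o(\beta).
\end{equation}
For $\nu$ large, \eqref{h1} and \eqref{h2} give
\begin{equation}\label{h3}
\nn{\rho^{-1}hS_j}\lesssim\nu^{-1/2}\beta+o(\beta).
\end{equation}

\emph{Step 2: propagation.} We write $\Pi_{4\nu}z$ by Duhamel's formula from \eqref{eqz}, and we estimate the gradient of each contribution in $L^2(\mathcal U)$, where $\mathcal U=\{t\in[2T,BT],\ x\in t\Omega\}$. In each of the moving frames, $\mathcal U$ lies in $T\lesssim|x|\lesssim T$. Conjugation by $\G_j$ shifts the symbol of $\Pi_{4\nu}$ by $v_j/2$.

By \eqref{smooth2}, \eqref{far} and \eqref{h3}, the sources $i\zeta'\eps$, $\zeta f(\eps)$ and $\G_jhS_j$ contribute at most $T^{1/2}(C\nu^{-1/2}\beta+o(\beta))$.

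It remains to treat $\G_j(1-h)S_j$. In the frame of the $j$th soliton, its frequencies satisfy $|\tau|\leq9\nu^2$ and, after the projection, $|\xi|^2\geq10\nu^2$. On this set the operator $i\partial_t+\Delta-c_j$ is elliptic. The Duhamel integral is therefore $\mathsf m(D_t,D_x)S_j$, where $\mathsf m$ is smooth, and $\langle\xi\rangle\mathsf m$ and its first derivatives in $\xi$ are bounded. Hence
\[ \|\langle x\rangle\mathsf m(D_t,D_x)S_j\|_{L^2H^1}\leq C_\nu\nn{\langle x\rangle S_j}\leq C_\nu T^{1/2}\beta. \]
The contribution on $\mathcal U$ is at most $C_\nu T^{-1/2}\beta$, which finishes the proof.
\end{proof}

\subsection{End of the proof}\label{sec:end}

The operator $\nabla(1-\Pi_{4\nu})$ has a Schwartz kernel, and $t\Omega$ is at distance at least $r_0t/2$ from the complement of $t\Omega'$. So Lemma \ref{mass} implies that
\[ \int_{2T}^{BT}\int_{t\Omega}\big(|\eps|^2+|\nabla(1-\Pi_{4\nu})\eps|^2\big)=o(T\beta^2). \]
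As $\nu$ is arbitrarily large in Lemma \ref{high}, we get $\int_{2T}^{BT}\Gamma\,dt=o(T\beta^2)$. By \eqref{peak},
\[ \beta^2\lesssim G(2T)\leq o(\beta^2)+G(BT)\leq o(\beta^2)+\beta^2/B, \]
with an implicit constant independent of $B$. This is a contradiction for $B$ large. Proposition \ref{expo} is proved for $p\neq1+\frac4d$.

\section{The critical case}\label{sec:crit}

Let $p=1+\frac4d$. We go through Section \ref{sec:exp} and give the changes.

\subsection{Modulation of the scale}

We add a parameter $\omega_j(t)\to c_j$, and now $Q_j$, $L_j$, $\varrho_j$ correspond to $c=\omega_j(t)$. The operators $\G_j$ and $\T_j$ keep their definitions. Let $c_*=\|xQ_1\|_{L^2}^2$, where $Q_1$ stands here for the ground state with $c=1$. Then $(\Lambda Q_j,|x|^2Q_j)=-c_*/\omega_j$. By \eqref{algc}, we can impose
\[ (\eps_j,i\varrho_j)=0,\qquad(\eps_j,xQ_j)=0,\qquad(\eps_j,|x|^2Q_j)=0. \]
Equations \eqref{eqeps} and \eqref{eqepsj} hold with $D_j=\dot\theta_j+c_j-\omega_j+i\dot y_j\cdot\nabla$, provided that $-\frac{i\dot\omega_j}{2\omega_j}\Lambda Q_j$ is added to $D_jQ_j$. Let $b_j=(\eps_j,i\Lambda Q_j)$. Testing against $\varrho_j$, $i|x|^2Q_j$ and $\Lambda Q_j$, we find
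\begin{equation}\label{modc}
\dot\theta_j=\omega_j-c_j+O(\delta^2),\qquad\dot\omega_j=\frac{8\omega_j^2}{c_*}b_j+O(\delta^2),\qquad\dot b_j=2\omega_jm_j+O(\delta^2).
\end{equation}
The estimates on $\dot y_j$, $\dot m_j$, $\dot\pi_j$ and \eqref{locstr} are unchanged.

\subsection{Square integrability}

Here $M(Q_j)$ is constant and $E(Q_j)=0$. Step 1 of the proof of Lemma \ref{L2} holds with $H_j=E_j+\omega_jM_j$. By the last assertion of Proposition \ref{coer}, $b_j$ does not appear in \eqref{Hj}. Moreover, \eqref{virial} gives $\dot I_j=2E_j+\E$. Thus $E_j\equiv0$, and $P_j\equiv0$, $|\pi_j|^2\equiv0$ as before.

The function $\wt M_j$ from the proof of Lemma \ref{back} satisfies $|\wt M_j'|\lesssim\delta^2/t$ and, by \eqref{modc}, $\wt M_j=(b_j/\omega_j)'+O(\delta^2)$. Integrating $(t\wt M_j)'$ gives $\tau|\wt M_j(\tau)|\lesssim\D(\tau)$. Integrating $(t|\wt M_j|)'$ then gives $\int_{t_0}^\tau|\wt M_j|\lesssim\D(\tau)$. Since $M_j$ and $2m_j$ are equal to $\wt M_j+O(\delta^2)+O(t^{-\infty})$, we obtain $(\omega_j-c_j)M_j\equiv0$ and $m_j^2\equiv0$. Hence \eqref{key} holds, and Lemma \ref{L2} follows.

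With $\omega_j$ in place of $c_j$ in \eqref{weinstein}, the proof of Lemma \ref{back} gives $\delta^2+|m_j|+|\pi_j|+|\dot y_j|\lesssim G$. If $G\lesssim e^{-2\gamma t}$, then $\omega_j-c_j$ and $\theta_j$ are $O(e^{-\gamma t})$ by \eqref{modc}, and we are done. Otherwise, we choose $T$ and $\beta$ as in \eqref{peak}. By Section \ref{sec:end}, it suffices to prove Lemmas \ref{mass} and \ref{high}.

Let $\wt b_j=8\omega_j^2b_j/c_*$. On $[T,+\infty)$, \eqref{modc} gives $\wt b_j'=O(\beta^2)$ and, for $s\geq1$,
\[ \theta_j(t+s)-\theta_j(t)=s(\omega_j(t)-c_j)+\tfrac12s^2\wt b_j(t)+O(s^3\beta^2). \]
We use this for $s$ and $2s$, with $s=\sigma\beta^{-2/3}$ and $\sigma^3=\beta+\sup_{t\geq T}|\theta_j|$. Since $\sigma\to0$, we get
\begin{equation}\label{scale}
|\omega_j-c_j|+|\dot\theta_j|=o(\beta^{2/3}),\qquad|\wt b_j|+|\dot\omega_j|=o(\beta^{4/3})\qquad\text{on }[T,+\infty).
\end{equation}

\subsection{Proof of Lemma \ref{mass}}

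After extraction, $T^3\beta^2$ is bounded or tends to infinity.

In the first case, \eqref{scale} gives $|\omega_j-c_j|=o(1/T)$ and $|\dot\omega_j|=o(T^{-1/2}\beta)$. The additional sources $(L_{\omega_j}-L_{c_j})w_j$ and $\frac{i\dot\omega_j}{2\omega_j}\chi_T\Lambda Q_j$ are then $o(\beta)$ for $\|\cdot\|_*$. The previous proof applies, with the forms $n_j$ associated with $L_{c_j}$.

In the second case, let $\zeta$ be as in the proof of Lemma \ref{high}. On its support, $I_j=-2b_j+O(T^{1/2}\beta^2)$. By \eqref{modc} and \eqref{scale},
\[ b_j=-\frac{c_*}8\Big(\frac1{\omega_j}\Big)'+O(\beta^2),\qquad\frac1{\omega_j}-\frac1{c_j}=-\frac{\dot\theta_j}{c_j^2}+O(\beta^{4/3}). \]
Starting from $\dot I_j=2E_j+\E$, three integrations by parts give
\[ \int\zeta E_j\,dt=\frac{c_*}{8c_j^2}\int\zeta'''\theta_j\,dt+O(T^{-1}\beta^{4/3})+o(T\beta^2)=o(T\beta^2), \]
because $T^3\beta^2\to+\infty$. On the other hand, $M_j=O(\beta^2)$, so \eqref{cons} and \eqref{Hj} give
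\[ \sum_j\frac{E_j}{c_j}=\sum_j\frac{H_j}{c_j}+\int\chi_*|\eps|^2+o(\beta^2)\geq\frac1C\|\eps\|_{L^2}^2-o(\beta^2). \]
Hence $\int\zeta\|\eps\|_{L^2}^2\,dt=o(T\beta^2)$, which implies Lemma \ref{mass}.

\subsection{Proof of Lemma \ref{high}}

Only \eqref{h2} needs a new argument. Let $\varsigma=\beta^{2/3}+T^{-1}$, so that $T^{1/2}\varsigma^2\to0$.

The source $S_j$ contains the additional term $-i\zeta\dot\omega_je^{i\theta_j}(\partial_\omega Q_j)(\cdot-y_j)$. Replacing $\dot\omega_j$ by $\wt b_j$ costs $O(\beta^2\rho^2)$. The resulting function has a time derivative which is $O((\beta^2+\beta^{4/3}\varsigma)\rho^2)$. So the image of this term under $\rho^{-1}h$ is $o(\beta)$ in $L^2L^2$.

By \eqref{modc} and \eqref{scale}, $\partial_tV_j=V_j^1+O(\varsigma^2\rho^2)$, where $|V_j^1|\lesssim\varsigma\rho^2$ and $|\partial_tV_j^1|\lesssim\varsigma^2\rho^2$. Here $V_j^1$ consists of the term containing $\wt\zeta'$ and of the term containing $\dot\theta_j$, with $\dot\theta_j$ replaced by $\omega_j-c_j$. In particular, $\nn{\rho^{-1}[h,V_j]z_j}\lesssim\varsigma T^{1/2}\beta$. Combined with \eqref{h1}, for the multiplier $\wt h$ associated with $\nu/2$, this gives
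\[ \nn{\rho\wt hz_j}\lesssim\beta+\varsigma T^{1/2}\beta. \]
Now we expand $V_j(t-s)$ to first order in the convolution with $\mathsf k$:
\[ [h,V_j]z_j=V_j^1\,\big((s\mathsf k)*z_j\big)+F,\qquad\nn{\rho^{-1}F}\lesssim\varsigma^2T^{1/2}\beta. \]
The Fourier transform of $s\mathsf k(s)$ is supported in $8\nu^2\leq|\tau|\leq9\nu^2$, where the symbol of $\wt h$ equals $1$. Therefore
\[ \nn{\rho^{-1}[h,V_j]z_j}\lesssim\varsigma\nn{\rho\wt hz_j}+\varsigma^2T^{1/2}\beta=o(\beta). \]
This proves \eqref{h2}, and completes the proof of Proposition \ref{expo}.

\appendix

\section{Proof of Lemma \ref{number}}\label{appA}

The positivity used below is that of the Krein signature, see \cite{CPV}. The passage from local decay to Strichartz estimates follows \cite{RS}.

\emph{Step 1: functional calculus.} For $W=(w,\bar w)$, the equation $i\partial_tw=Lw$ becomes $i\partial_tW=\HH W$ on $L^2(\R^d,\mathbb C^2)$, where
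\[ \HH=\HH_0+\mathcal V,\quad\HH_0=\sigma_3(-\Delta+c),\quad\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\mathcal V=\frac{Q^{p-1}}2\begin{pmatrix}-p-1&1-p\\p-1&p+1\end{pmatrix}. \]
Let $\langle\cdot,\cdot\rangle$ be the Hermitian product of $L^2$. The forms $\langle\sigma_3\cdot,\cdot\rangle$ and $\langle\sigma_3\HH\cdot,\cdot\rangle$ are Hermitian and are preserved by $e^{-it\HH}$. Let $X_d$ be the complex span of the $(Z,\bar Z)$ for $Z\in\Z_c$, and let $X_c=(\sigma_3X_d)^\perp$. By Proposition \ref{coer}, $L^2=X_d\oplus X_c$, both spaces are invariant, and $\langle\sigma_3\HH\cdot,\cdot\rangle$ is an equivalent scalar product on $X_c\cap H^1$.

By Stone's theorem, $\HH$ is self-adjoint on this Hilbert space. For a bounded Borel function $\mathsf g$ on $\R$, we extend $\mathsf g(\HH)$ by zero on $X_d$. Then $\langle\sigma_3\mathsf g(\HH)W,W'\rangle=\langle\sigma_3W,\bar{\mathsf g}(\HH)W'\rangle$. By duality and interpolation, $\mathsf g(\HH)$ is bounded on $H^{-1}$ and on $L^2$, with norm at most $C\sup|\mathsf g|$.

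If $\mathsf g\geq0$ is supported in $[c,+\infty)$, then $\langle\sigma_3\mathsf g(\HH)W,W\rangle\geq0$, as one sees by writing $\mathsf g(\lambda)=\lambda\cdot\mathsf g(\lambda)/\lambda$. Let $\mathsf E(\Sigma)=\mathbf 1_\Sigma(\HH)$. For $\Sigma\subset[c,+\infty)$, $W\in\operatorname{Ran}\mathsf E(\Sigma)$ and $W'\in L^2$, the Cauchy-Schwarz inequality gives
\[ |\langle\sigma_3W,W'\rangle|=|\langle\sigma_3W,\mathsf E(\Sigma)W'\rangle|\lesssim\langle\sigma_3W,W\rangle^{1/2}\|W'\|_{L^2}. \]
Thus $\langle\sigma_3\cdot,\cdot\rangle$ is equivalent to the $L^2$ product on $\operatorname{Ran}\mathsf E(\Sigma)$, and $\HH$ is self-adjoint for it.

\emph{Step 2: local decay.} The compact operator $\rho(\HH_0-z)^{-1}\rho$ extends analytically across $(c,+\infty)$ from each half-plane. Its norm tends to zero as $\re z\to+\infty$ in each closed half-plane \cite{DMT,Agmon}. We have
\[ \big(1+\rho(\HH_0-z)^{-1}\rho\cdot\rho^{-2}\mathcal V\big)\,\rho(\HH-z)^{-1}\rho=\rho(\HH_0-z)^{-1}\rho. \]
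By the analytic Fredholm theorem, $\rho(\HH-z)^{-1}\rho$ extends meromorphically across $(c,+\infty)$ from each side, with residues of finite rank. It is bounded for $\re z$ large. By Step 1, a real pole $\lambda$ is simple, and its residue is $-\rho\mathsf E(\{\lambda\})\rho$ from both sides.

Consequently, $\HH$ has finitely many eigenvalues in $[c+\eta^2,+\infty)$, each of finite multiplicity, and the jump of the weighted resolvent is bounded on this half-line. Let $\Sigma$ be this half-line with the eigenvalues removed, and let $\mathsf P=\mathsf E(\Sigma)$. By Stone's formula, $\|\rho\mathsf E(I\cap\Sigma)\rho\|\leq C_\eta|I|$ for every interval $I$. This is Kato's criterion \cite{Kato66} for $\rho$ to be smooth with respect to $\HH$ on $\operatorname{Ran}\mathsf P$. Hence
\begin{equation}\label{kato}
\nn{\rho e^{-it\HH}\mathsf PW_0}\leq C_\eta\|W_0\|_{L^2}.
\end{equation}

\emph{Step 3: Strichartz estimate.} Let $W=(W_1,W_2)=e^{-it\HH}\mathsf PW_0$. Then $(i\partial_t-\HH_0)W=\mathcal VW$, and $\rho^{-1}\mathcal VW\in L^2L^2$ by \eqref{kato}. The function $W$ is a superposition of modes $e^{-it\lambda}$ with $\lambda\geq c+\eta^2$. Split $W_1=W_1'+W_1''$ smoothly, with frequencies $|\xi|\leq\eta/2$ and $|\xi|\geq\eta/4$ respectively.

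The equation is elliptic on the Fourier supports of $W_1'$ and $W_2$. These functions thus belong to $L^2H^1\cap L^\infty L^2$, which is contained in $L^qL^r$ by the Gagliardo-Nirenberg inequality. For $W_1''$, we use Duhamel's formula, the dual of the first estimate in \eqref{smooth}, the free Strichartz estimate and the Christ-Kiselev lemma, with $q>2$. We obtain $\|W\|_{L^qL^r}\leq C_\eta\|W_0\|_{L^2}$. By duality, this and \eqref{kato} give, for every interval $I$,
\begin{equation}\label{dual}
\Big\|\int_Ie^{is\HH}\mathsf PF(s)\,ds\Big\|_{L^2}\leq C_\eta\|F\|_*.
\end{equation}

\emph{Step 4: the form $n$.} Let $\psi_c(\lambda)=\psi(\lambda-c)$, and define
\[ n(w,w')=\re\big\langle\sigma_3\psi_c(\HH)\mathsf P(w,\bar w),(w',\bar w')\big\rangle. \]
By Step 1, $n$ is symmetric, nonnegative, bounded uniformly in $\eta$, and invariant under the linearized flow.

For (i), subtract from $\mathsf P(w,\bar w)$ the Duhamel integral of $\mathsf P(F,-\bar F)$, which is $O(\|F\|_*)$ in $L^\infty L^2$ by \eqref{dual}. The difference solves the equation with the sole source $\mathsf P(g,-\bar g)$. For such a solution the identity in (i) is exact, and the estimate follows.

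For (ii), note that $\psi_c(\HH_0)=\operatorname{diag}(\psi(-\Delta),0)$. It thus suffices to show that $\psi_c(\HH)\mathsf P-\psi_c(\HH_0)$ is compact from $H^1$ to $L^2$. The operator $\psi_c(\HH)(1-\mathsf P)$ has finite rank. The difference $\mathsf g(\HH)-\mathsf g(\HH_0)$ is compact on $L^2$ for $\mathsf g(\lambda)=(\lambda-z)^{-1}$, by the resolvent identity, and so for all $\mathsf g\in C_0(\R)$ by density. Finally, if $|\mathsf g|\leq1$ is supported in $|\lambda|\geq k$, then $\mathsf g(\HH)$ and $\mathsf g(\HH_0)$ have norm $O(k^{-1})$ from $H^2$ to $L^2$, hence $O(k^{-1/2})$ from $H^1$ to $L^2$. Splitting $\psi_c$ into two such pieces and letting $k\to\infty$ concludes the proof. \qed

\section{Proof of Proposition \ref{diff}}\label{appB}

We write $\|w\|_{[t]}=\|w\|_{S^1([t,t+1])}$ and $|F|_{[t]}=\|F\|_{L^1([t,t+1],H^1)}$. By Proposition \ref{expo} and the Strichartz estimates, every $N$-soliton satisfies $\|u-R\|_{[t]}\lesssim e^{-\gamma t}$.

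\emph{Step 1: the nonlinear term.} Let $3\kappa=\gamma\vartheta$. If $\|w_1\|_{[t]}+\|w_2\|_{[t]}\lesssim e^{-\gamma t}$, then
\begin{equation}\label{NL}
\Big|f(R+w_1)-f(R+w_2)-\sum_jf'(R_j)(w_1-w_2)\Big|_{[t]}\lesssim e^{-3\kappa t}\|w_1-w_2\|_{[t]}.
\end{equation}
Indeed, $f'(R)-\sum_jf'(R_j)$ is $O(e^{-2\gamma t})$ in $W^{1,\infty}$. With $w=w_1-w_2$ and $\xi=sw_1+(1-s)w_2$, the function $(f'(R+\xi)-f'(R))w$ and its gradient are bounded by a constant times
\[ (|\xi|+|\xi|^{p-1})(|w|+|\nabla w|)+(1+|\xi|^{p-2})|\nabla\xi||w|+|\xi|^\vartheta|w|. \]
We conclude by \eqref{prod2} and $|\xi|^\vartheta\leq e^{-\gamma\vartheta t}+e^{\gamma(1-\vartheta)t}|\xi|$.

\emph{Step 2: the linear flow.} Let $\A w=i\Delta w+i\sum_jf'(R_j)w$ and $\ell_jw=(w,iY_j^-)$. We set
\[ \wt\A w=\A w+\sum_je_j(\ell_jw)Y_j^+, \]
with $\wt\A=\A$ if $p\leq1+\frac4d$. The function $r_j=(\partial_t-\A-e_j)Y_j^+$ is $O(e^{-2\gamma t})$ in $H^1$. If $\partial_tw=\A w+F$ and $Z\in\Z_j$, then
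\begin{equation}\label{coord}
\frac d{dt}(w,i\G_jZ)=-(w,\G_jL_jZ)+(F,i\G_jZ)+O(e^{-2\gamma t}\nh w).
\end{equation}
We claim that, for every $\sigma>0$, the propagator $\mathsf U$ of $\partial_tw=\wt\A w$ satisfies
\begin{equation}\label{growth}
\|\mathsf U(t,s)\|_{H^1\to H^1}\leq C_\sigma e^{\sigma(s-t)}\qquad\text{for }T_\sigma\leq t\leq s.
\end{equation}

Let $w$ be a solution, and let $\mathbf a$ be the vector of the $(w,i\G_jZ)$, for all $j$ and for $Z$ in the basis of $\Z_j$. By \eqref{coord}, $\dot{\mathbf a}=\mathsf B\mathbf a+O(e^{-2\gamma t}\nh w)$ for a constant matrix $\mathsf B$. Its eigenvalues are $0$ and the $e_j$, because the term added to $\A$ moves $-e_j$ to $0$. Consider
\[ \mathcal F=\int|\nabla w|^2-\sum_j(f'(R_j)w,w)+\sum_j\int\phi_j\Big[\big(c_j+\tfrac14|v_j|^2\big)|w|^2-v_j\cdot\im(\bar w\nabla w)\Big]. \]
By \eqref{coereq} and localization, $\nh w^2\leq C\mathcal F+C'|\mathbf a|^2$.

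In $\dot{\mathcal F}$, the terms containing $f'(R_j)$ are, up to $O(e^{-2\gamma t}\nh w^2)$, those obtained for a single soliton with $\phi_j=1$. They cancel, since the flow of $L_j$ preserves $(L_jw,w)$. The other terms contain a derivative of $\phi_j$ or come from $\wt\A-\A$. Hence
\[ |\dot{\mathcal F}|\lesssim t^{-1}\nh w^2+|\mathbf a|\nh w. \]
Let $\mathsf K=\sup_{T_\sigma\leq t\leq s}e^{-\sigma(s-t)}\nh{w(t)}$. Integrating backwards from $s$, we find
\[ |\mathbf a(t)|\leq C_\sigma e^{\sigma(s-t)}\big(\nh{w(s)}+e^{-2\gamma T_\sigma}\mathsf K\big),\qquad \mathsf K^2\leq C_\sigma\big(\mathsf K\nh{w(s)}+\mathsf K^2/T_\sigma\big), \]
with $C_\sigma$ independent of $T_\sigma$. This proves \eqref{growth} for $T_\sigma$ large.

As a consequence, let $\mu>0$ and $|F|_{[t]}\leq e^{-\mu t}$ for large $t$. Then $z(t)=-\int_t^\infty\mathsf U(t,s)F(s)\,ds$ is the only exponentially decaying solution of $(\partial_t-\wt\A)z=F$. By the Strichartz estimates, it satisfies
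\begin{equation}\label{inverse}
\|z\|_{[t]}\leq C_\mu e^{-\mu t}.
\end{equation}

\emph{Step 3: proof of (i).} Choose $\mu\in(e_j+\kappa,e_j+2\kappa)$, different from all the $e_k$. We look for $u=\varphi+w$ with
\[ w=A_je^{-e_jt}Y_j^++z+\sum_kb_k(t)Y_k^+. \]
Let $F(w)=i[f(\varphi+w)-f(\varphi)-\sum_kf'(R_k)w]$. Then $u$ solves \eqref{NLS} as soon as
\[ \dot b_k+e_kb_k=-e_k\ell_kz,\qquad(\partial_t-\wt\A)z=F(w)-A_je^{-e_jt}r_j-\sum_kb_kr_k. \]
Let $z$ be in the unit ball for the norm $\sup_{t\geq t_0}e^{\mu t}\|z\|_{[t]}$. We solve the equation for $b_k$ with $b_k(t_0)=0$ if $e_k>\mu$, and by integration from $+\infty$ if $e_k<\mu$. Then $b_k$ is linear in $z$, and $|b_k|\lesssim e^{-\mu t}$ uniformly in $t_0$. By \eqref{NL} and \eqref{inverse}, the second equation defines a map whose size and Lipschitz constant on the ball are $O(e^{-\kappa t_0})$. For $t_0$ large, its fixed point gives $u$.

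\emph{Step 4: proof of (ii).} Let $w=u-\varphi$, and suppose that $\|w\|_{[t]}\lesssim e^{-\mu t}$, which is true for $\mu=\gamma$. By \eqref{NL}, $|(\partial_t-\A)w|_{[t]}\lesssim e^{-(\mu+3\kappa)t}$. In the supercritical case, integrating \eqref{coord} for $Z=Y_{c_j}^-$ gives
\[ \ell_jw=A_je^{-e_jt}+O(e^{-(\mu+2\kappa)t}), \]
where $A_j=0$ unless $\mu\leq e_j<\mu+2\kappa$. Let $z=w-\sum_jA_je^{-e_jt}Y_j^+$, with $z=w$ if $p\leq1+\frac4d$. Then $|(\partial_t-\wt\A)z|_{[t]}\lesssim e^{-(\mu+2\kappa)t}$, and \eqref{inverse} gives $\|z\|_{[t]}\lesssim e^{-(\mu+2\kappa)t}$.

If some $A_j$ is nonzero, (ii) holds with $\lambda=\min\{e_j\,;\,A_j\neq0\}$. Otherwise, we repeat the argument with $\mu+2\kappa$. If this never stops, $w$ decays faster than any exponential. But \eqref{NL} and the Strichartz estimates give $\nh{w(t)}\leq C\nh{w(t+1)}$ for large $t$, with a fixed constant $C$. Hence $w=0$, which contradicts $u\neq\varphi$. \qed

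\end{document}
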